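# Artin's conjecture for large residue fields, and the conjectures of Ax and Kato–Kuzumaki

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every hypersurface of degree $d$ in more than $d^2$ variables over a $p$-adic field has a zero-cycle of degree one. This completes the proof of the Kato–Kuzumaki conjecture for $p$-adic fields. We show that Artin's conjecture on $p$-adic forms holds whenever the residue field is large in terms of the degrees and the ramification index, in every residue characteristic. We also reduce the bound for the exceptional primes in the Ax–Kochen theorem to $(2d)^{2^{d^2+1}}$. The main ingredient is a geometric Chevalley–Warning theorem over truncated discrete valuation rings. Its simplest case proves Ax's conjecture that every perfect pseudo-algebraically closed field is $C_1$.

## 1. Introduction

Throughout, $f_1,\dots,f_r$ are forms of degrees $d_1,\dots,d_r\ge1$ in $n$ variables, and $Y\subset\mathbf P^{n-1}$ is the scheme they define. A *zero* is a nontrivial common zero. A *$p$-adic field* is a finite extension of $\mathbf Q_p$. A field is $C_i$ if every form of degree $d$ in more than $d^i$ variables has a zero. It is *PAC* if every geometrically integral variety over it has a rational point.

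### Previous results

Artin conjectured that forms over a $p$-adic field have a zero if $n>\sum d_i^2$. Terjanian [Te] disproved this, but Ax and Kochen [AK] proved it when $p$ is large in terms of the degrees. For one form of degree $d$ over $\mathbf Q_p$, the best general explicit bound I know is Brown's ([Br]; see [HB2]):
$$p\ \ge\ 2^{2^{2^{2^{2^{d^{11^{4d}}}}}}}.$$

Denef [De] and Loughran, Skorobogatov and Smeets [LSS] explained the Ax–Kochen theorem geometrically: solubility at almost all primes is governed by the splitting of degenerate fibres. The splitting needed for Artin's problem was proved in residue characteristic zero by Colliot-Thélène [CT], using a theorem of Kollár [Ko]. All these arguments discard finitely many residue characteristics. They leave three problems open.

1. **Large residue fields of fixed characteristic.** Artin's conjecture was known for all sufficiently large residue fields only for special degrees. These include one form of degree $2,3,5,7$ or $11$ (see [LL], [BK]), systems of quadratic forms [HB1], and a cubic together with a quadratic form [Za]. Heath-Brown [HB2] asks about systems of cubic forms.

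2. **Zero-cycles.** Kato and Kuzumaki [KK] proposed a replacement for Artin's conjecture with no exceptional primes. For $p$-adic fields it amounts to three properties, $C_0^2$, $C_1^1$ and $C_2^0$. The first is classical, and the second is due to Wittenberg [Wi]; see [GK] for recent work. The third says that a hypersurface of degree $d$ in more than $d^2$ variables has a zero-cycle of degree one. It was known for prime $d$ [KK].

3. **Ax's conjecture.** Ax [Ax] asked whether every perfect PAC field is $C_1$. This was known in characteristic zero [Ko], and for fields that contain an algebraically closed field or have abelian absolute Galois group (see [FJ, §21.3]).

### New results

**Theorem A.** *Let $K$ be a $p$-adic field and let $n>\sum d_i^2$. For every prime $\ell$, forms $f_1,\dots,f_r$ over $K$ have a zero in an unramified extension of $\ell$-power degree. Hence $Y$ has a zero-cycle of degree one. In particular $p$-adic fields are $C_2^0$, and the Kato–Kuzumaki conjecture holds for them.*

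**Theorem B.** *Let $K$ be a $p$-adic field with residue field $\mathbf F_q$ and ramification index $e$ over $\mathbf Q_p$. Let $n\ge n_0:=1+\sum d_i^2$. Forms $f_1,\dots,f_r$ over $K$ have a zero in $K$ in each of the following cases:*

1. *$q>q_0(d_1,\dots,d_r;e)$, for a constant independent of $p$;*
2. *$p>(2d_1\cdots d_r)^{2^{n_0}}$, with $q$ and $e$ arbitrary.*

Thus, for given degrees and ramification index, Artin's conjecture fails for only finitely many $p$-adic fields. The reduced norm of a division algebra of degree $d$ shows that $d^2$ variables do not suffice. I do not make $q_0$ explicit, and for the finitely many primes not covered by (2) I do not remove its dependence on $e$.

Both theorems rest on the following one.

**Theorem C.** *Let $k$ be a perfect PAC field of any characteristic.*

1. *Forms over $k$ have a zero if $n>\sum d_i$. In particular, Ax's conjecture holds.*
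2. *Let $K$ be the fraction field of an excellent henselian discrete valuation ring with residue field $k$. Forms over $K$ have a zero if $n>\sum d_i^2$.*

Excellence is automatic if the ring is complete or if $K$ has characteristic zero. In mixed characteristic, (2) does not follow from (1) by the usual count of coefficients, because the Witt polynomials have exponentially growing degrees.

The first corollary extends Colliot-Thélène's splitting theorem to all residue characteristics.

**Corollary D.** *Let $\mathcal O$ be any discrete valuation ring. Let $\mathcal Y$ be a regular, proper, flat $\mathcal O$-scheme with generic fibre $Y$, where $n>\sum d_i^2$. Then the special fibre has a geometrically irreducible component of multiplicity one.*

**Corollary E.** *Let $F$ have transcendence degree $j$ over a $p$-adic field. Every hypersurface of degree $d$ in more than $d^{j+2}$ variables over $F$ has a zero-cycle of degree one. Every cubic form in more than $3^{j+2}$ variables over $F$ has a zero in $F$.*

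The last assertion is the cubic analogue, proposed in [HB2], of Leep's theorem [Le] on quadratic forms.

### The method

We regard the solutions of the congruences $f_i\equiv0 \pmod{\pi^{m_i}}$ as a variety over the residue field, and look for a Galois-stable irreducible subvariety. To find it we study families of approximate solutions in an auxiliary variable $u$. Two such families can be fused by placing them at $u=0$ and $u=[a]$ and letting $a$ tend to $0$. Fusing a nearly optimal family with its conjugates forces it to concentrate along a Galois-stable irreducible set. Homogeneity prevents that set from consisting only of highly divisible vectors.

Several ideas are borrowed. The invariant $\theta$ below is modelled on Mustață's jet formula for the log canonical threshold [Mu]. Rescaling arcs on a cone appears in [EM]. Colliding points is the idea behind Beilinson–Drinfeld fusion. Here it replaces the Kollár–Shokurov connectedness theorem used in [Ko], so that neither resolution of singularities nor vanishing theorems are needed.

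## 2. A geometric Chevalley–Warning theorem

Let $\mathcal O$ be a discrete valuation ring with uniformiser $\pi$ and perfect residue field $k$. Put $\Gamma=\operatorname{Gal}(\bar k/k)$ and fix $m\ge1$. Only $\mathcal O/\pi^m$ matters in §§2–3, so we may assume that $\mathcal O$ is complete. In these two sections, varieties are identified with their sets of $\bar k$-points.

Let $\breve{\mathcal O}$ be the completion of the maximal unramified extension of $\mathcal O$, and let $R=\breve{\mathcal O}/\pi^m$. Following Greenberg [G1], there is a $\Gamma$-equivariant bijection $R\to\bar k^m$, written $w\mapsto(w_0,\dots,w_{m-1})$, with the following properties.

* **(R1)** The ring operations are polynomial maps defined over $k$. The subset $k^m$ corresponds to $\mathcal O/\pi^m$.
* **(R2)** The element $0$ is the origin. Two elements are congruent modulo $\pi^j$ if and only if their first $j$ coordinates agree.
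* **(R3)** The multiplicative Teichmüller lift is $[a]=(a,0,\dots,0)$. There are integers $\kappa_l\ge1$ with $[a]w=(a^{\kappa_0}w_0,\dots,a^{\kappa_{m-1}}w_{m-1})$.

In equal characteristic, take the coefficients in $\bar k[\pi]/\pi^m$ and $\kappa_l=1$. In mixed characteristic, write $\breve{\mathcal O}=\bigoplus_{0\le i<e}W(\bar k)\pi^i$, and let $w_{i+eb}$ be the $b$-th Witt coordinate of the coefficient of $\pi^i$. Then $\kappa_{i+eb}=p^b$. In either case put $\kappa=\max_l\kappa_l$.

Thus $R^n$ is an affine space of dimension $mn$. Let the $f_i$ have coefficients in $\mathcal O$, and let $s,m_1,\dots,m_r$ be integers between $1$ and $m$. Define closed subsets
$$X=\{x\in R^n: f_i(x)\in\pi^{m_i}R\text{ for all }i\},\qquad B=(\pi^sR)^n .$$

**Theorem 2.1.** *If $\sum d_im_i<ns$, then $X$ contains a $\Gamma$-stable irreducible closed subset that is not contained in $B$.*

## 3. Proof of Theorem 2.1

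### Families of arcs

An *arc* is an element $\gamma\in R[u]^n$. The set $J_N=(R[u]/u^N)^n$ is an affine space of dimension $mnN$. A *cylinder* is the inverse image in $R[u]^n$ of a closed subset of some $J_N$. The maps $J_{N+1}\to J_N$ are coordinate projections, so irreducibility and codimension of cylinders are well defined.

A *family* is an irreducible cylinder containing the zero arc. For an integer $t\ge0$, an arc $\gamma$ *has level $t$* if
$$f_i(\gamma)\in(\pi^{m_i},u^{d_it})\subset R[u]\qquad\text{for all }i.$$
A family has level $t$ if all its arcs do. Define
$$\theta=\inf\left\{\frac{\operatorname{codim}C}{t}\ :\ t\ge1,\ C\text{ a family of level }t\right\}.$$

The arcs of level $1$ form a cylinder that contains $0$ and is defined by $\sum d_im_i$ equations. An irreducible component through $0$ is a family of level $1$, so
$$0\le\theta\le\sum d_im_i<ns. \tag{1}$$
We do not need the infimum to be attained.

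**Lemma 3.1 (fusion).** *Let $C_1,C_2$ be families of levels $t_1,t_2$ and codimensions $c_1,c_2$. There is a family $C\subset C_1\cap C_2$ of level $t_1+t_2$ and codimension $c_1+c_2$.*

*Proof.* Choose $N\ge\max_i d_i(t_1+t_2)$ such that $C_1,C_2$ come from closed subsets $\bar C_1,\bar C_2$ of $J_N$. Let $V\cong J_{2N}$ be the space of arcs of degree less than $2N$. Consider
$$\Phi:\mathbf G_m\times V\to\mathbf G_m\times J_N\times J_N,\qquad (a,\gamma)\mapsto\bigl(a,\ \gamma(u),\ \gamma(u+[a])\bigr),$$
where the last two entries are taken modulo $u^N$.

This is an isomorphism of varieties. Indeed, over $\mathbf Z[T,T^{-1}]$ the Chinese remainder theorem shows that $g\mapsto(g(u),g(u+T))\bmod u^N$ is an invertible linear map on polynomials of degree less than $2N$. Substitute $T=[a]$ and $T^{-1}=[a^{-1}]$ in its matrix and in the inverse matrix. By (R1) and (R3), this gives mutually inverse morphisms.

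Hence $W^\circ=\Phi^{-1}(\mathbf G_m\times\bar C_1\times\bar C_2)$ is irreducible of dimension $1+\dim V-c_1-c_2$. Let $W$ be its closure in $\mathbf A^1\times V$. Since $W^\circ$ contains $\mathbf G_m\times\{0\}$, the fibre $W_0$ over $a=0$ contains the zero arc. By Krull's principal ideal theorem, every component of $W_0$ has codimension $c_1+c_2$ in $V$. Choose a component through $0$, regard it as a subset of $J_{2N}$, and let $C$ be the corresponding family.

The conditions $\gamma(u)\in C_1$ and $\gamma(u+[a])\in C_2$ are closed in $\mathbf A^1\times V$. They hold on $W^\circ$, hence on $W$. Setting $a=0$ gives $C\subset C_1\cap C_2$.

It remains to check the level. For $(a,\gamma)\in W^\circ$, the image of $f_i(\gamma)$ in $(R/\pi^{m_i})[u]$ is divisible by $u^{d_it_1}$ and by $(u-[a])^{d_it_2}$. These two polynomials are comaximal, because $[a]$ is a unit. So the remainder of $f_i(\gamma)$ on division by the monic polynomial
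$$u^{d_it_1}(u-[a])^{d_it_2}$$
has all its coefficients in $\pi^{m_i}R$. The coefficients of the remainder are morphisms $\mathbf A^1\times V\to R$, so this condition is closed and holds on $W$. At $a=0$ it says that $\gamma$ has level $t_1+t_2$. This property depends only on $\gamma\bmod u^{2N}$, so it holds on $C$. ∎

**Lemma 3.2 (division).** *Let $C$ be a family of level $t$, and let $1\le j\le t$. Suppose that for every $\gamma\in C$ the coefficients of $1,u,\dots,u^{j-1}$ lie in $B$. Then*
$$\operatorname{codim}C\ \ge\ \theta t+(ns-\theta)j .$$

*Proof.* Put $c=\operatorname{codim}C$, and let $C$ come from $\bar C\subset J_N$ with $N>j$. The condition $\gamma\equiv0\pmod{u^j}$ is the vanishing of $mnj$ coordinates. By hypothesis, $snj$ of them already vanish on $\bar C$. So the locus in $\bar C$ where $\gamma\equiv0\pmod{u^j}$ has a component through $0$ of dimension at least
$$mnN-c-(m-s)nj.$$

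Division by $u^j$ identifies this component with an irreducible closed subset of $J_{N-j}$ containing $0$. The corresponding family $C'$ has codimension at most $c-nsj$.

If $\gamma'\in C'$, then $u^j\gamma'\in C$. By homogeneity, $u^{d_ij}f_i(\gamma')\in(\pi^{m_i},u^{d_it})$. Thus $C'$ has level $t-j$. It follows that $c-nsj\ge\theta(t-j)$, by the definition of $\theta$ if $j<t$ and trivially if $j=t$. ∎

### Orders of contact

An arc $\gamma$ defines a morphism $\mathbf A^1\to R^n$, $z\mapsto\gamma([z])$. For a closed subset $Z\subset R^n=\mathbf A^{mn}$ with radical ideal $I(Z)$, put
$$\operatorname{ord}_\gamma Z=\min_{h\in I(Z)}\ \operatorname{ord}_{z=0}\,h\bigl(\gamma([z])\bigr)\ \in\ \mathbf Z_{\ge0}\cup\{\infty\}.$$

**Lemma 3.3.** *Let $Z,Z'\subset R^n$ be closed.*

1. *For every integer $N\ge1$, the arcs with $\operatorname{ord}_\gamma Z\ge N$ form a cylinder.*
2. *$\operatorname{ord}_\gamma(Z\cup Z')\le\operatorname{ord}_\gamma Z+\operatorname{ord}_\gamma Z'$.*
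3. *There is $\mu\ge1$, independent of $\gamma$, such that $\operatorname{ord}_\gamma(Z\cap Z')\ge\mu^{-1}\min(\operatorname{ord}_\gamma Z,\operatorname{ord}_\gamma Z')$.*
4. *There is $\mu\ge1$ such that $\operatorname{ord}_\gamma X\ge t/\mu$ for every $t$ and every arc $\gamma$ of level $t$.*
5. *If the coefficient of $u^b$ in $\gamma$ is not in $B$, then $\operatorname{ord}_\gamma B\le\kappa b$.*

*Proof.* By (R3), for any $g\in R[u]$ all coordinates of $[z]^Ng([z])$ are divisible by $z^N$. Since addition is polynomial, the coordinates of $\gamma([z])$ modulo $z^N$ depend only on the image of $\gamma$ in $J_N$, and they depend polynomially on it. This proves (1).

Part (2) follows from $I(Z)I(Z')\subset I(Z\cup Z')$. Part (3) follows from the Nullstellensatz, which gives $I(Z\cap Z')^\mu\subset I(Z)+I(Z')$ for some $\mu$.

For (4), the set $X$ is defined by the polynomials $x\mapsto f_i(x)_l$ with $l<m_i$. The ideal they generate therefore contains a power $I(X)^\mu$. If $\gamma$ has level $t$, then by (R2) and (R3) each of these polynomials, evaluated at $\gamma([z])$, is divisible by $z^t$.

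For (5), we may take $b$ minimal. Some entry $g\in R[u]$ of $\gamma$ then satisfies $g\equiv u^bg^*\pmod{\pi^s}$ with $g^*(0)\notin\pi^sR$. Choose $l<s$ with $g^*(0)_l\ne0$. By (R2) and (R3),
$$g([z])_l=z^{b\kappa_l}\,g^*([z])_l,$$
which has order exactly $b\kappa_l$. The corresponding coordinate function on $R^n$ belongs to $I(B)$. ∎

### The minimal centre

Call a closed set $Z\subset R^n$ a *centre* if there is $\varepsilon>0$ with the following property. For every $\eta>0$ there are $t\ge1$ and a family $C$ of level $t$ such that
$$\operatorname{codim}C\le(\theta+\eta)t\qquad\text{and}\qquad \operatorname{ord}_\gamma Z\ge\varepsilon t\ \text{ for all }\gamma\in C. \tag{2}$$

**Step 1. $X$ is a centre.** This follows from the definition of $\theta$ and Lemma 3.3(4).

**Step 2. If a union $Z\cup Z'$ of two closed sets is a centre, then $Z$ or $Z'$ is a centre.** Take $C$ as in (2) for $Z\cup Z'$. By Lemma 3.3(1) and (2), it is covered by the two cylinders
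$$\{\gamma:\operatorname{ord}_\gamma Z\ge\varepsilon t/2\},\qquad\{\gamma:\operatorname{ord}_\gamma Z'\ge\varepsilon t/2\}.$$
Being irreducible, $C$ lies in one of them. One of the two alternatives occurs for arbitrarily small $\eta$.

**Step 3. If $Z$ is a centre and $\sigma\in\Gamma$, then $Z\cap\sigma Z$ is a centre.** Take $C$ as in (2). The coefficients of the $f_i$ are fixed by $\sigma$. So $\sigma C$ is a family with the same level and codimension, and its arcs have contact at least $\varepsilon t$ with $\sigma Z$.

Lemma 3.1 gives a family $C'\subset C\cap\sigma C$ of level $2t$ and codimension at most $(\theta+\eta)\cdot2t$. By Lemma 3.3(3), its arcs satisfy
$$\operatorname{ord}_\gamma(Z\cap\sigma Z)\ge\frac{\varepsilon}{2\mu}\cdot2t .$$
Here $\mu$ depends only on $Z$ and $\sigma$, and not on $\eta$.

**Step 4. No centre is contained in $B$.** Suppose that $Z\subset B$ is a centre. We may assume $\varepsilon\le1$. Take $C$ as in (2), so that $\operatorname{ord}_\gamma B\ge\varepsilon t$ on $C$. Put $j=\lceil\varepsilon t/\kappa\rceil$; then $1\le j\le t$. By Lemma 3.3(5), the first $j$ coefficients of every arc of $C$ lie in $B$. Lemma 3.2 gives
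$$(\theta+\eta)t\ \ge\ \theta t+(ns-\theta)\,\varepsilon t/\kappa .$$
Thus $\eta\ge(ns-\theta)\varepsilon/\kappa$ for every $\eta>0$. This contradicts (1).

**Conclusion.** By Step 1 and noetherianity, $X$ contains a minimal centre $Z$. By Step 4, $Z$ is not contained in $B$; in particular it is nonempty. By Step 2 it is irreducible. By Step 3, $Z\subset\sigma Z$ for every $\sigma\in\Gamma$, so $Z$ is $\Gamma$-stable. This proves Theorem 2.1. ∎

## 4. Proofs of Theorems A and C and the corollaries

**Proof of Theorem C.** In Theorem 2.1, the set $Z\setminus B$ is nonempty, irreducible, locally closed and $\Gamma$-stable. Since $k$ is perfect, it comes from a geometrically integral $k$-variety. If $k$ is PAC, this variety has a $k$-point. By (R1), we obtain the following statement.

> $(*)$ If $\sum d_im_i<ns$, there is $y\in\mathcal O^n$ with $y\not\equiv0\pmod{\pi^s}$ and $f_i(y)\equiv0\pmod{\pi^{m_i}}$ for all $i$.

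Part (1) is the case $\mathcal O=k[[\pi]]$ and $m=s=m_i=1$.

For part (2), scale the forms so that their coefficients lie in $\mathcal O$. We use Greenberg's approximation theorem [G2]. Since $\mathcal O$ is excellent and henselian, it provides $h\ge1$ such that every solution in $\mathcal O^n$ of the congruences $f_i\equiv0\pmod{\pi^h}$ is congruent modulo $\pi$ to an exact solution.

Choose $s>h\sum d_i$, and put $m_i=d_is+h$ and $m=\max m_i$. Then
$$\sum d_im_i=s\sum d_i^2+h\sum d_i<s(n-1)+s=ns.$$
Take $y$ as in $(*)$, and write $y=\pi^bx$ with $b<s$ and $x\in\mathcal O^n$ nonzero modulo $\pi$. Then $f_i(x)$ has valuation at least $m_i-d_ib\ge h$. Greenberg's theorem gives an exact solution congruent to $x$ modulo $\pi$, which is therefore nontrivial. ∎

**Proof of Theorem A.** Let $K_\ell$ be the union of the unramified extensions of $K$ of $\ell$-power degree. Its valuation ring is a henselian discrete valuation ring of characteristic zero. Its residue field is an infinite algebraic extension of a finite field, so it is perfect, and it is PAC by the Lang–Weil estimates.

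Theorem C(2) gives a zero over $K_\ell$, hence over a finite subextension. Taking $\ell=2$ and $\ell=3$, we find closed points of $Y$ of coprime degrees. ∎

**Proof of Corollary E.** Let $K$ be the $p$-adic ground field. We have just seen that $K_\ell$ is $C_2$. By the Lang–Nagata theorem [La], [Na], an extension of transcendence degree $j$ of a $C_2$ field is $C_{j+2}$. So the form has a zero over a compositum $FK_\ell$, hence over a cyclic extension of $F$ of $\ell$-power degree. Taking $\ell=2,3$ proves the first assertion.

For a cubic form take $\ell=2$. It has a zero over a tower of quadratic extensions. A zero of a cubic form descends through a quadratic extension: the line joining two distinct conjugate zeros either lies in the hypersurface or meets it in a third point, which is rational. ∎

We will use the following standard construction twice. Every field $k_1$ has a regular extension that is PAC, obtained by repeatedly adjoining function fields of geometrically integral varieties [FJ, §13.4]. Its perfect closure $l$ is a perfect PAC field in which $k_1$ is separably closed. If $k_1$ contains the residue field $k$ of a discrete valuation ring $\mathcal O$, there is a complete discrete valuation ring $\mathcal O_L\supset\mathcal O$ with the same uniformiser and residue field $l$ [Ma, Theorem 29.1]. Write $L$ for its fraction field. Theorem C(2) gives
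$$Y(L)\neq\emptyset\qquad\text{if }n>\textstyle\sum d_i^2. \tag{3}$$

**Proof of Corollary D.** Take $k_1=k$. By (3) and properness, $\mathcal Y$ has an $\mathcal O_L$-point. Let $y$ be the image of the closed point. The local homomorphism $\mathcal O_{\mathcal Y,y}\to\mathcal O_L$ shows that $\pi\notin\mathfrak m_y^2$. So the special fibre is regular at $y$. Hence $y$ lies on a unique component $Z$, and $Z$ has multiplicity one.

The algebraic closure of $k$ in $k(Z)$ lies in the normal ring $\mathcal O_{Z,y}$, so it embeds in $l$. Thus $k$ is separably closed in $k(Z)$, which means that $Z$ is geometrically irreducible. ∎

## 5. The explicit bound

We prove Theorem B(2) by specialising the point in (3). The argument combines Jung's method of successive discriminants with Cohen's use of roots of derivatives [Co].

Let $K$ be a $p$-adic field with valuation ring $\mathcal O$ and residue field $k=\mathbf F_q$. Construct $L$ as in §4 with $k_1=k(t_1,t_2,\dots)$, and let $v$ be its normalised valuation. Then $k$ is algebraically closed in $l$, and $L$ has infinite transcendence degree over $K$.

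**Proposition 5.1.** *Let $Y$ be any smooth, geometrically integral projective $K$-variety of dimension $\nu$ and degree $\delta$. If $Y(L)\ne\emptyset$ and $p>(2\delta)^{2^{\nu+2}}$, then $Y(K)\ne\emptyset$.*

We use Abhyankar's lemma [SGA1, XIII, §5] in the following form.

> Let $S$ be a connected regular noetherian scheme, and $H\subset S$ a regular divisor whose points have residue characteristic $p$. Let $V\to S\setminus H$ be a connected finite étale cover whose Galois closure has degree prime to $p$. Then the normalisation of $S$ in $V$ is finite over $S$. Étale locally near $H$, it is a disjoint union of covers $y^b=h$, where $h$ is a local equation of $H$ and $p\nmid b$.

The condition on the Galois closure holds whenever the cover has degree less than $p$.

### Points over the residue field

Call a smooth connected $k$-variety $U$ *$M$-rich* if every geometrically connected finite étale cover of $U$ of degree at most $M$ has a $k$-point. The variety $\operatorname{Spec}k$ is $M$-rich for all $M$. If $U$ is $MD$-rich, then a connected finite étale cover of $U$ of degree at most $D$ is $M$-rich.

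**Lemma 5.2.** *Let $M,D\ge1$ and $p>(MD)^2$. Let $U$ be $M$-rich, and let $E\subset\mathbf A^1_U$ be a closed subscheme, finite étale over $U$ of degree at most $D$. Then $\mathbf A^1_U\setminus E$ is $M$-rich.*

*Proof.* Let $V$ be a geometrically connected finite étale cover of $\mathbf A^1_U\setminus E$ of degree at most $M$. Let $\bar V$ be the normalisation of $\mathbf P^1_U$ in $V$. Abhyankar's lemma, applied to the divisor $E\sqcup\infty$, shows that $\bar V$ is finite flat over $\mathbf P^1_U$ and smooth over $U$.

In the Stein factorisation $\bar V\to U'\to U$, the map $U'\to U$ is therefore finite étale of degree at most $M$. Also $U'$ is geometrically connected, because $\bar V$ is. So $U'$ has a $k$-point $y$.

The fibre $\bar V_y$ is a smooth, projective, geometrically connected curve. Let $g$ be its genus, and let $b\ge1$ be the number of its geometric points outside $V_y$. The curve $V_y$ is a tame étale cover, of degree at most $M$, of the affine line minus at most $D$ geometric points. The Riemann–Hurwitz formula gives $2g-2+b\le M(D-1)$, so $2g+b-1\le MD$. By Weil's bound,
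$$\#V_y(k)\ \ge\ q+1-2g\sqrt q-b\ \ge\ q-MD\sqrt q\ >\ 0. \qquad ∎$$

### Charts

A *chart* is a pair $(A,\xi)$ such that:

* $A$ is a noetherian, flat, $\pi$-adically complete $\mathcal O$-algebra;
* $A/\pi$ is a smooth $k$-algebra and a domain;
* $\xi:A\to\mathcal O_L$ is an $\mathcal O$-algebra homomorphism.

Put $A_K=A[1/\pi]$. Call the chart $M$-rich if its special fibre $\operatorname{Spec}A/\pi$ is $M$-rich.

The ring $A$ is a regular domain, since $\pi$ is a nonzerodivisor in its Jacobson radical and $A/\pi$ is a regular domain. The special fibre is geometrically connected, since it is connected and has an $l$-point. Each $A/\pi^j$ is smooth over $\mathcal O/\pi^j$, so every $k$-point of the special fibre lifts to a homomorphism $A\to\mathcal O$.

**Lemma 5.3.** *Let $(A,\xi)$ be a chart.*

1. *Let $\Lambda$ be a connected finite étale $A_K$-algebra whose Galois closure has degree prime to $p$. Let $S$ be the integral closure of $A$ in $\Lambda$. Then $\pi S=\mathfrak q^b$ for a prime ideal $\mathfrak q$, and $S/\mathfrak q$ is finite étale over $A/\pi$ of degree at most $\deg\Lambda$. Every $\beta\in\Lambda^\times$ satisfies $\beta\in\mathfrak q$, $\beta\in S^\times$ or $\beta^{-1}\in\mathfrak q$.*

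2. *Suppose the chart is $MD$-rich. Let $G\in A_K[T]$ be monic of degree at most $D<p$, with invertible discriminant. Let $c\in L$ be a root of $\xi(G)$. Then there are an $M$-rich chart $(A',\xi')$ extending $(A,\xi)$ and a root $\tilde c\in A'_K$ of $G$ with $\xi'(\tilde c)=c$.*

*Proof.* (1) Put $\mathfrak q=\sqrt{\pi S}$. By Abhyankar's lemma, $S$ is regular and finite over $A$, and $S/\mathfrak q$ is finite étale over $A/\pi$ of degree at most $\deg\Lambda$. The ring $S$ is a $\pi$-adically complete domain, so $S/\mathfrak q$ has no nontrivial idempotents. Being regular, $S/\mathfrak q$ is a domain.

Thus $V(\mathfrak q)$ is the only prime divisor of $\operatorname{Spec}S$ outside $\operatorname{Spec}\Lambda$. Every unit of $\Lambda$, including $\pi$, therefore generates a fractional ideal that is a power of $\mathfrak q$. This gives the remaining assertions.

(2) Let $\Lambda$ be the connected factor of $A_K[T]/(G)$ through which the homomorphism to $L$ defined by $\xi$ and $c$ factors. Apply (1). The integral closure $S$ maps to $\mathcal O_L$, so $\pi\mathcal O_L=(\mathfrak q\mathcal O_L)^b$. This forces $b=1$. Take $A'=S$, and let $\tilde c$ be the class of $T$. ∎

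**Lemma 5.4.** *Let $i\ge0$ and $M,D\ge1$, and suppose that*
$$p>M^2(4D)^{2^{i+1}-2}.$$
*Let $x\in L^i$ have algebraically independent coordinates over $K$. Let $P\in K[X_1,\dots,X_i]$ be nonzero of degree at most $D$. Then there are an $M$-rich chart $(A,\xi)$ and $a\in A_K^i$ with $\xi(a)=x$ and $P(a)\in A_K^\times$.*

*Proof.* We use induction on $i$. For $i=0$ take $A=\mathcal O$. Let $i\ge1$, so that $p>(4MD)^2$.

We may assume that $P$ is nonconstant and squarefree. After a $K$-linear change of coordinates and scaling, $P$ is monic in $T=X_i$, and its degree in $T$ equals its total degree. Up to scalars, the same is then true of its nonconstant $T$-derivatives and of their factors. Write $x=(x',x_i)$.

*Choice of a root.* Consider all roots in $L$ of the polynomials $\partial_T^jP(x',T)$ with $0\le j<\deg P$. They form a finite set, which is nonempty because the last polynomial is linear. None of them equals $x_i$, by algebraic independence. Choose such a root $c$ for which $\rho=v(x_i-c)$ is maximal.

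Let $G$ be an irreducible factor of the relevant derivative, monic in $T$, with $G(x',c)=0$. Let $H$ be the squarefree part of $PG$. Its discriminant $\Delta$ with respect to $T$ is a nonzero polynomial in $i-1$ variables of degree at most $4D^2$.

Apply the induction hypothesis to $x'$ and $\Delta$, with $(MD,4D^2)$ in place of $(M,D)$. This is allowed because
$$(MD)^2(16D^2)^{2^i-2}\le M^2(4D)^{2^{i+1}-2}.$$
Then apply Lemma 5.3(2) to $G$ and $c$. We obtain an $M$-rich chart $(A',\xi')$, a point $a'\in(A'_K)^{i-1}$ and an element $\tilde c\in A'_K$ such that
$$\xi'(a')=x',\qquad \xi'(\tilde c)=c,\qquad H(a',\tilde c)=0,\qquad \Delta(a')\in(A'_K)^\times.$$
Put $U=\operatorname{Spec}A'/\pi$. Choose $b\in\mathbf Z$ such that
$$Q(T)=\pi^{-b}P(a',\tilde c+\pi^\rho T)$$
lies in $A'[T]$ and has nonzero reduction $\bar Q$ modulo $\pi$.

*The zero set of $\bar Q$.* Split $H(a',T)$ over a connected Galois cover $\Lambda$ of $A'_K$ whose group embeds in the symmetric group on $2D<p$ letters. Let $S$ and $\mathfrak q$ be as in Lemma 5.3(1).

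Distinct roots of $H(a',T)$ differ by units of $\Lambda$, and $\tilde c$ is one of these roots. So each root $\beta$ of $Q$ is zero or a unit of $\Lambda$, and distinct roots of $Q$ differ by units of $\Lambda$. Hence
$$Q=\lambda\prod_{\beta\in S}(T-\beta)\prod_{\beta\notin S}(1-\beta^{-1}T),\qquad\lambda\in\Lambda^\times,$$
where $\beta^{-1}\in\mathfrak q$ in the second product. Both $Q$ and $Q/\lambda$ lie in $S[T]$ and are nonzero modulo $\mathfrak q$, so $\lambda\in S^\times$.

Over $S/\mathfrak q$ we therefore have $\bar Q=\bar\lambda\prod_{\beta\in S}(T-\bar\beta)$. By Lemma 5.3(1), any two of the $\bar\beta$ are equal or differ by a unit. It follows that the leading coefficient of $\bar Q$ is a unit on $U$. It also follows that the reduced zero scheme $E\subset\mathbf A^1_U$ of $\bar Q$ becomes a disjoint union of at most $D$ sections after a finite étale surjective base change. So $E$ is finite étale over $U$ of degree at most $D$. By Lemma 5.2, $\mathbf A^1_U\setminus E$ is $M$-rich.

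*The given point avoids $E$.* Put $\tau=(x_i-c)/\pi^\rho\in\mathcal O_L$. The polynomial $\xi'(Q)\in\mathcal O_L[T]$ has nonzero reduction, because the leading coefficient of $\bar Q$ is a unit.

Suppose that $\bar\tau$ is a root of this reduction, of multiplicity $\mu\ge1$. Since $\mu\le\deg P<p$, it is a simple root of the $(\mu-1)$-th derivative. By Hensel's lemma, $\partial_T^{\mu-1}\xi'(Q)$ has a root $\tau'\in\mathcal O_L$ congruent to $\tau$ modulo $\pi$. Then $c'=c+\pi^\rho\tau'$ is a root of $\partial_T^{\mu-1}P(x',T)$ with $v(x_i-c')>\rho$. This contradicts the choice of $c$. So $\xi'(Q)(\tau)$ is a unit.

*The new chart.* Let $A$ be the $\pi$-adic completion of $A'[T,1/Q]$, and extend $\xi'$ to $\xi$ by $T\mapsto\tau$. This is a chart with special fibre $\mathbf A^1_U\setminus E$, so it is $M$-rich. The point $a=(a',\tilde c+\pi^\rho T)$ satisfies $\xi(a)=x$ and $P(a)=\pi^bQ\in A_K^\times$. ∎

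**Proof of Proposition 5.1.** By homogeneous Noether normalisation and the primitive element theorem, there are a finite linear projection $Y\to\mathbf P^\nu$ and an affine linear function generating $K(Y)$ over $K(X_1,\dots,X_\nu)$. The minimal polynomial $G(X,T)$ of this function is monic in $T$ and has total degree $\delta$. Its discriminant $\Delta$ is nonzero of degree at most $\delta^2$. The variety $\{G=0,\ \Delta\ne0\}$ is normal, so it is isomorphic to the open subset $Y^\circ$ of $Y$ lying over $\{\Delta\neq0\}\subset\mathbf A^\nu$.

Choose étale coordinates, defined over $K$, near an $L$-point of $Y$. By the inverse function theorem, their values on $L$-points fill an open ball in $L^\nu$. Since $L/K$ has infinite transcendence degree, this ball contains a point with algebraically independent coordinates. So $K(Y)$ embeds in $L$ over $K$. This gives $(x,c)\in Y^\circ(L)$, where the coordinates of $x\in L^\nu$ are algebraically independent.

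Apply Lemma 5.4 to $x$ and $\Delta$, with $M=\delta$ and $D=\delta^2$. This is allowed because
$$\delta^2(2\delta)^{2^{\nu+2}-4}<(2\delta)^{2^{\nu+2}}<p.$$
Lemma 5.3(2) then gives a $1$-rich chart $(A',\xi')$ and a point of $Y^\circ(A'_K)$. The special fibre of this chart is geometrically connected, so it has a $k$-point. Lift this point to a homomorphism $A'\to\mathcal O$. The image of our $A'_K$-point lies in $Y^\circ(K)$. ∎

**Proof of Theorem B(2).** Setting variables equal to zero, we may assume $n=n_0$. We may also assume that some $d_i>1$, so that $\nu=n-1-r\ge1$.

Since $\mathbf P^{n-1}(K)$ is compact, the systems that have a zero form a closed subset of the space of coefficients. The systems that define a smooth complete intersection are dense, so it suffices to treat those. Such a $Y$ is geometrically integral of degree $d_1\cdots d_r$, and $\nu+2\le n_0$. By (3), $Y(L)\ne\emptyset$. Now apply Proposition 5.1. ∎

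## 6. Large residue fields

We use the unramified Ax–Kochen–Ershov theorem in the following form (see [vdD], [AJ]).

> Let $K^*$ be a henselian valued field of characteristic zero, with perfect residue field $k^*$ of characteristic $p>0$. Suppose that its value group is elementarily equivalent to $\mathbf Z$ and has least positive element $v(p)$. Then $K^*$ is elementarily equivalent to $W(k^*)[1/p]$.

**Proof of Theorem B(1).** We may assume $n=n_0$. Let $K_0$ be the maximal unramified subextension of $K/\mathbf Q_p$, so that $[K:K_0]=e$. Expanding in a basis of $K/K_0$ turns each $f_i$ into $e$ forms of degree $d_i$ over $K_0$. The new system has $en>e\sum d_i^2$ variables. It therefore suffices to prove the theorem for $e=1$ and every list of degrees.

Suppose this fails for some list. Then there are counterexamples over fields $K_j=W(\mathbf F_{q_j})[1/p_j]$ with $q_j\to\infty$. By Theorem B(2), the primes $p_j$ are bounded. Passing to a subsequence, we may assume that they all equal $p$.

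Let $K^*$ be a nonprincipal ultraproduct of the valued fields $K_j$. The existence of a system with the given degrees and number of variables, and with no zero, is a first-order statement. It holds in $K^*$, and hence in $W(k^*)[1/p]$, where $k^*$ is the ultraproduct of the fields $\mathbf F_{q_j}$.

But $k^*$ is perfect, and it is PAC by the Lang–Weil estimates [Ax]. This contradicts Theorem C(2). ∎
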